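# The exact grand potential of ABJ(M) theory at all levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the grand canonical partition function of ABJ(M) theory on the three-sphere is given, at every level and rank difference, by the conjectured formula in terms of the refined topological string on local $\mathbb P^1\times\mathbb P^1$. The overall factor, which does not depend on the chemical potential, is fixed by normalization at zero fugacity. More generally, we establish the topological string/spectral theory correspondence for this geometry at all $\hbar>0$, and we prove that its instanton series converges. The closed formulae known in the $\mathcal N=8$ theories were derived by assuming this conjecture. We obtain theta function representations, and an extension of the partition function to an entire function of $N$, at every integer level.

## 1 Introduction

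Localization expresses the three-sphere partition function of ABJ(M) theory [1] as a matrix integral [2], which describes an ideal Fermi gas [3]. Its perturbative large $N$ expansion sums to an Airy function [3,4]. For the exponentially small corrections there is a complete conjecture, due to Hatsuda, Mariño, Moriyama and Okuyama [5,6] and extended to ABJ theory in [7]. It involves the Gopakumar–Vafa (GV) and Nekrasov–Shatashvili (NS) free energies of local $\mathbb P^1\times\mathbb P^1$.

Starting from this conjecture, Codesido, Grassi and Mariño [8] wrote the grand partition functions of the three $\mathcal N=8$ theories in terms of Jacobi theta functions. Further cases were treated under the same assumption in [9]. The conjecture itself became an instance of the topological string/spectral theory (TS/ST) correspondence [10].

There has been partial progress towards a proof. A four-dimensional limit was established through Painlevé III, and the conjectured determinant was related to $q$-Painlevé equations [11,12]. The tau function of the latter was constructed as a Fredholm determinant on a circle [13]. There are also results on the spectrum at special or complex $\hbar$ [14]. The closest work on ABJM theory is that of Boldis, Korchemsky and Testa [15], who derive several of the conjectured relations from an ansatz for the instanton expansion. We are not aware of a proof of the formula for the determinant at any finite level.

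In this paper we prove it for all real $\hbar>0$, in a strip of masses that contains every ABJ(M) theory. We assume no ansatz, and we obtain an equality of analytic functions. We do not evaluate the overall normalization in closed form, so the expression for $A(k)$ proposed in [16] is not part of our result.

The proof computes the trace of the resolvent from two copies of one Riemann–Hilbert problem, at $\hbar$ and at $4\pi^2/\hbar$. The first copy produces the membrane instantons and the second the worldsheet instantons. Several tools are taken from earlier work. The Riemann–Hilbert problem and its expansion in minors are due to Gavrylenko [13], following [17,18]. Blowup equations were used to pass from an isomonodromic system to a spectral problem in [19]. Products of solutions with their modular duals appear in [14,20], and the one-wall solution and the form of the resolvent come from [21]. The main new steps are the bound of section 3 and the evaluation of the trace in section 5.

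Section 2 states the result and the published facts we use. Section 3 proves convergence. Section 4 solves the Baxter equation, and section 5 computes the determinant. Section 6 applies the result to ABJ(M) theory, and section 7 lists open questions. Appendix A treats the one-wall problem.

## 2 The Fermi gas and its grand potential

### 2.1 The spectral determinant

Let $\hbar=\pi b^2>0$ and $\delta=\pi+\hbar/2$, and let $\Phi_b$ be Faddeev's quantum dilogarithm. We study $\Xi(\mu)=\det(1+e^\mu\rho)$, where

$$
\rho(y,y')=\frac{V(y-\lambda)V(y+\lambda)}{4\hbar\cosh\frac{\pi(y-y')}{2\hbar}},\qquad 
V(y)=e^{y/4}\,\frac{\Phi_b\big(\frac{y}{2\pi b}+\frac{ib}{4}\big)}{\Phi_b\big(\frac{y}{2\pi b}-\frac{ib}{4}\big)} .\tag{2.1}
$$

The function $V$ is analytic for $|\mathrm{Im}\,y|<\delta$ and decays like $e^{-|y|/4}$. The Fredholm series then shows that $\Xi$ is continuous in $\hbar$ and analytic for $|\mathrm{Im}\,\lambda|<\delta$. For

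$$
\hbar=\pi k,\qquad \lambda=i\pi(k/2-M),\qquad 0\le M\le k, \tag{2.2}
$$

the functional equations of $\Phi_b$ reduce the numerator of $\rho$ to

$$
\frac{1}{e^{y/2}+(-1)^Me^{-y/2}}\prod_{l=-(M-1)/2}^{(M-1)/2}\tanh\frac{y+2\pi i l}{2k}.
$$

This is the ABJ(M) weight, so $\Xi=\sum_N Z(N,k;M)e^{N\mu}$ in the normalization of [8].

For real $\lambda$, Kashaev, Mariño and Zakany [22, section 2.1] showed that

$$
\Xi=\det(1+\kappa\,\mathsf O^{-1}),\qquad \mathsf O=2\cosh\mathsf p+2\Lambda\cosh\mathsf x,\qquad[\mathsf x,\mathsf p]=i\hbar, \tag{2.3}
$$

with $\Lambda=e^\lambda$ and $\kappa=e^{\mu+\lambda/2}$. Here $\mathsf O^{-1}$ is of trace class. We regard $\mathsf O$ as a sum of quadratic forms; the range of the inverse given in [22] lies in its form domain.

### 2.2 The grand potential

We write $[u]=2\sinh(u/2)$, $\varepsilon=i\hbar$ and $q=e^\varepsilon$. The constant term of a Laurent series is denoted by $\langle\cdot\rangle$. A tilde denotes the modular dual: $\tilde\hbar=4\pi^2/\hbar$, while $x,a,\lambda,T$ are multiplied by $2\pi/\hbar$.

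The quantum mirror map is defined by

$$
y(X)+\frac1{y(X/q)}=\kappa+\Lambda(X+X^{-1}),\qquad a=\langle\log y\rangle . \tag{2.4}
$$

For large $|\kappa|$, iteration on $|X|=1$ is a contraction and gives a unique solution close to $\kappa$. Hence $a-\log\kappa$ is a series in $\kappa^{-2}$ that converges uniformly in $\hbar$. We set

$$
\mu_{\rm eff}=a-\lambda/2,\qquad T_1=2a-2\lambda,\qquad T_2=2a,\qquad Q_i=e^{-T_i},\qquad t=\Lambda^2 .
$$

The refined free energy is

$$
\mathcal F(\varepsilon_1,\varepsilon_2)=\sum_{d=(d_1,d_2)}\sum_{w\ge1}\frac{\Omega_d(w\varepsilon_1,w\varepsilon_2)}{w[w\varepsilon_1][w\varepsilon_2]}\,Q^{wd}, \tag{2.5}
$$

$$
\Omega_d=\sum_{j_L,j_R}(-1)^{2j_L+2j_R}N^d_{j_L,j_R}\,\chi_{j_L}\big(e^{(\varepsilon_1-\varepsilon_2)/2}\big)\,\chi_{j_R}\big(e^{(\varepsilon_1+\varepsilon_2)/2}\big).
$$

We use its standard properties [23]:

- The spins are $O(|d|^2)$, where $|d|=d_1+d_2$, and $2j_L+2j_R$ is odd.
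- $\Omega_d(\varepsilon,-\varepsilon)$ is symmetric under $d_1\leftrightarrow d_2$.
- The only class with $d_1=0$ is $(0,1)$, for which $\Omega_d=-2\cosh\frac{\varepsilon_1+\varepsilon_2}2$.
- The part with $d_1>0$ is the logarithm of Nekrasov's function $\sum t^{|Y|}\prod_u[u]^{-1}$. The sum runs over pairs of partitions $Y=(Y_+,Y_-)$, and $u$ runs over the tangent weights at Coulomb parameters $\pm a$.

Let $F_{\rm GV}=\mathcal F(\varepsilon,-\varepsilon)$ and $F_{\rm NS}=i\lim_{\varepsilon_2\to0}\varepsilon_2\mathcal F(\varepsilon,\varepsilon_2)$. With $D=a\partial_a+\lambda\partial_\lambda+\hbar\partial_\hbar$, the conjectured grand potential without its constant term is

$$
J(\mu)=\frac{2\mu_{\rm eff}^3}{3\pi\hbar}+\Big(\frac{\pi}{3\hbar}-\frac{\hbar}{12\pi}-\frac{\lambda^2}{2\pi\hbar}\Big)\mu_{\rm eff}+F_{\rm GV}(\tilde T,\tilde\hbar)+\frac{D-1}{2\pi}F_{\rm NS}(T,\hbar). \tag{2.6}
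$$

The last two terms are combined class by class, which cancels their poles in $\hbar$.

**Main result.** *Let $\hbar>0$ and $|\mathrm{Im}\,\lambda|<\pi+\hbar/2$. There is a $\mu_0$, locally uniform in $(\hbar,\lambda)$, such that (2.6) converges for $\mathrm{Re}\,\mu>\mu_0$. In this half-plane,*

$$
\boxed{\;\Xi(\mu)=e^{A(\hbar,\lambda)}\sum_{n\in\mathbb Z}e^{J(\mu+2\pi i n)}\;} \tag{2.7}
$$

*where $A$ does not depend on $\mu$.*

### 2.3 Blowup equations

Let $\log\mathcal Z(a,t)$ and $iW(a,t)$ be the parts of $F_{\rm GV}$ and $F_{\rm NS}$ with $d_1>0$. For example, $W=-t\coth(\varepsilon/2)/([2a-\varepsilon][2a+\varepsilon])+O(t^2)$. For $\nu=0,\frac12$ define

$$
\tau_\nu(s,t)=\sum_{n\in\mathbb Z+\nu}(-1)^{n-\nu}\,\frac{s^n\,t^{n^2-\nu^2}}{\ell_n}\,\mathcal Z(a+n\varepsilon,t), \tag{2.8}
$$

$$
\ell_0=1,\qquad \ell_{\pm1/2}=[2a],\qquad \ell_{n+1/2}\,\ell_{n-1/2}=[2a+2n\varepsilon]^2\,\ell_n^2 . \tag{2.9}
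$$

We use the blowup equations of Nakajima and Yoshioka [24, Theorem 2.4], with their parameters $(r,k,d)=(2,2\nu,j+1)$. Dividing them by Nekrasov's function and sending $\varepsilon_2\to0$ gives the identities of formal series

$$
\tau_\nu\big(e^{\partial_aW+2ja},\,q^jt\big)=j^{2\nu}\exp\big(\partial_\varepsilon W-j\,t\partial_tW\big),\qquad j=0,\pm1, \tag{2.10}
$$

where $0^0=1$.

## 3 Convergence of the instanton series

### 3.1 A bound on the BPS polynomials

The coefficients of $\log\mathcal Z=\sum c_dQ^d$ have poles at roots of unity. We first show that suitable finite differences are bounded uniformly. Take $|q|=1$, not a root of unity. Put $\mathsf F_{n,j}=\log\mathcal Z(a+n\varepsilon,q^jt)$ and

$$
z=\mathsf F_{0,1}+\mathsf F_{0,-1}-2\mathsf F_{0,0},\qquad v=\partial_aW+\mathsf F_{1/2,0}-\mathsf F_{-1/2,0},
$$

$$
R_{n,j}=\mathsf F_{n,j}-\mathsf F_{0,j}-n\,(\mathsf F_{1/2,0}-\mathsf F_{-1/2,0}).
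$$

We use the submultiplicative norms $\|\sum g_dQ^d\|_K=\sum_{|d|\le K}|g_d|\,r^{|d|}$.

Let $\phi_i\in[-\pi,\pi]$ equal $\hbar d_i$ modulo $2\pi$. The coefficient of $Q^d$ in $\mathsf F_{n,j}$ is $c_d\,e^{i(j-2n)\phi_1-2in\phi_2}$. In $z$ it is $c_d[d_1\varepsilon]^2$, whose modulus is comparable to $|c_d|\phi_1^2$. In $R_{n,j}$ the terms of order zero and one in $\phi$ cancel, so the coefficient is at most $Cn^2|c_d|(\phi_1^2+\phi_2^2)$. The symmetry $d_1\leftrightarrow d_2$ turns $\phi_2^2$ into $\phi_1^2$. Therefore

$$
\|R_{n,j}\|_K\le Cn^2\|z\|_K \tag{3.1}
$$

with an absolute constant $C$.

Since $R_{1/2,0}=R_{-1/2,0}$, equation (2.10) with $\nu=\frac12$, $j=0$ reads

$$
[v]=-\sum_{n\in\mathbb Z+\frac12,\ |n|\ge\frac32}(-1)^{n-\frac12}\,\frac{t^{n^2-\frac14}\ell_{1/2}}{\ell_n}\,e^{nv+R_{n,0}-R_{1/2,0}} . \tag{3.2}
$$

The three equations with $\nu=0$ give

$$
z=\log\frac{\Theta_0^2}{\Theta_1\Theta_{-1}},\qquad \Theta_j=1+\sum_{n\in\mathbb Z\setminus 0}(-1)^n\frac{(q^jt)^{n^2}e^{2jna}}{\ell_n}\,e^{nv+R_{n,j}} . \tag{3.3}
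$$

Now $\ell_n$ is a product of $4n^2$ factors $[2a+l\varepsilon]$. Each fraction under these sums is thus a power series in $Q$ of order at least $n^2$, with norm at most $(16r)^{n^2}$ for $r\le\frac12$. In particular, through order $K$ the right-hand sides involve $z$ and $v$ only through order $K-1$.

Suppose $\|z\|_{K-1},\|v\|_{K-1}\le1$. By (3.1), the sums have $K$-norm at most $\sum_{|n|\ge1}(C'r)^{n^2}$. For a small enough absolute constant $r$, this gives $\|z\|_K,\|v\|_K\le1$. By induction these bounds hold for all $K$.

It follows that the $Q^d$ coefficients of $\log\mathcal Z$ and of $W$, multiplied by $[d_1\varepsilon]^2$, are at most $C^{|d|}$. Möbius inversion of the sum over $w$ preserves this bound, because $(d,\varepsilon)\mapsto(d/w,w\varepsilon)$ leaves $d_1\varepsilon$ fixed. So the Laurent polynomials $[d_1\varepsilon]^2\Omega_d(\varepsilon,-\varepsilon)$ and $[d_1\varepsilon]^2\Omega_d(\varepsilon,0)$ are bounded by $C^{|d|}$ on the unit circle, and so are their coefficients.

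We divide by $(1-q^{d_1})^2$ as a power series in $q$. Since the degree is $O(|d|^2)$, this costs only a power of $|d|$. We conclude that *the coefficients of $\Omega_d(\varepsilon,-\varepsilon)$ and $\Omega_d(\varepsilon,0)$ grow at most exponentially in $|d|$.*

### 3.2 Cancellation of poles

The class $(0,1)$ contributes $U(T_2)$ to $J$, where

$$
\begin{aligned}
U(T)&=-\sum_{w\ge1}\frac{e^{-w\tilde T}}{2w\sin^2(w\tilde\hbar/2)}-\frac{D-1}{2\pi}\sum_{w\ge1}\frac{\cot(w\hbar/2)}{w^2}e^{-wT}\\
&=-\frac\pi2\sum_{\zeta>0}\mathrm{Res}\,\frac{\cot(\hbar\zeta/2)\,e^{-T\zeta}}{\zeta\sin^2\pi\zeta}.
\end{aligned}\tag{3.4}
$$

This is the function familiar from the conifold [25]. We read the last expression as a contour integral, which is continuous in $\hbar>0$. Placing the contour at distance $1/(1+|T|)$ from the real axis gives $|U|\le C(1+|T|)^2e^{-c\,\mathrm{Re}\,T}$ for $\mathrm{Re}\,T\ge1$.

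For a general class, let $n_d=\Omega_d(0,0)$. Since $2j_L+2j_R$ is odd, both

$$
\frac{\Omega_d(\varepsilon,-\varepsilon)-n_d}{[\varepsilon]^2}\qquad\text{and}\qquad\frac{\Omega_d(\varepsilon,0)-n_d\cosh(\varepsilon/2)}{[\varepsilon]}
$$

are Laurent polynomials in $q$, with coefficients bounded by $C^{|d|}$. The class $d$ therefore contributes $-\frac12n_d\,U(d\cdot T)$ plus terms without poles. Summing over $d$, we find that $J$ converges for large $\mathrm{Re}\,\mu$, locally uniformly in $(\hbar,\lambda)$, and

$$
|J(\mu)-J^{(\rm p)}(\mu)|\le C(1+|\mu|^2)\,e^{-c\,\mathrm{Re}\,\mu}. \tag{3.5}
$$

Here $J^{(\rm p)}$ is the cubic polynomial in (2.6), evaluated at $\mu$.

For large $\mathrm{Re}\,\mu$, (3.5) shows that $e^J$ has Gaussian decay in $\mathrm{Im}\,\mu$. The sum in (2.7) is then analytic in $\mu$ and $\lambda$ and continuous in $\hbar$. For large real $\mu$ it is dominated by $n=0$, so it does not vanish.

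By continuity and analytic continuation, it is now enough to prove (2.7) when **$\hbar/2\pi$ is a quadratic irrational, $\lambda$ is real, and $a$ is real and large.** We assume this in sections 4 and 5.

## 4 The Baxter equation and its modular dual

### 4.1 A Riemann–Hilbert problem

Let $\sigma=\mathrm{diag}(1,-1)$, and label rows and columns by signs. Define

$$
f_\alpha(z)=\sum_{l\ge0}f_{\alpha,l}z^l,\qquad f_{\alpha,l}=\prod_{r=1}^l\frac1{[r\varepsilon][2\alpha a+r\varepsilon]},\qquad 
B_{\eta\alpha}(z)=\frac{e^{\eta\alpha a/2}}{[2a]^{1/2}}\,f_\alpha(q^{\eta/2}z).
$$

The points $1,q,\dots,q^l$ are separated by at least $c/l$, so $\prod_{r\le l}|[r\varepsilon]|\ge C^{-l}$. Hence $|f_{\alpha,l}|\le(Ce^{-a})^l$, and $B=1+O(e^{-a})$ on any fixed disc. The recursion for $f_{\alpha,l}$ is equivalent to

$$
B(q^{1/2}z)\,e^{a\sigma/2}=\mathcal A(2\cosh a+z)\,B(q^{-1/2}z)\,e^{-a\sigma/2},\qquad \mathcal A(u)=\begin{pmatrix}u&-1\\1&0\end{pmatrix}. \tag{4.1}
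$$

It implies $\det B=1$.

Put $B_R(X)=B(\Lambda X)$ and $B_L(X)=\sigma_1B(\Lambda/X)\sigma_1$, with $\sigma_1$ the first Pauli matrix. As functions of $X$, they satisfy (4.1) with $\mathcal A_{R,L}=\mathcal A(2\cosh a+\Lambda X^{\pm1})$.

For $|s|=1$, set $b_R=B_Rs^{\sigma/2}$ and $b_L=B_L$. Since $b_Rb_L^{-1}$ is close to a constant, a Neumann series gives a factorization

$$
P=G_R\,b_R=G_L\,b_L . \tag{4.2}
$$

Here $G_R$ is analytic for $\frac12<|X|\le\infty$, $G_L$ is analytic for $|X|<2$, and both have determinant one. They depend smoothly on the parameters and are unique up to a common constant on the left.

Let $\Pi$ project onto non-negative powers of $X$, and let $\Pi_{R,L}=b_{R,L}^{-1}\Pi\, b_{R,L}$. The Widom constant of the symbol $b_Rb_L^{-1}$ is $\tau=\det(\Pi_R\Pi_L)$, taken on the range of $\Pi$. A prime will denote $d/dx$, where $X=e^x$. A dot will denote $d/da$ at fixed $\lambda$, with $s$ allowed to depend on $a$. Widom's formula [18] is

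$$
\dot\tau/\tau=\big\langle\mathrm{tr}\,P^{-1}P'\,(b_R^{-1}\dot b_R-b_L^{-1}\dot b_L)\big\rangle .
$$

Inserting (4.2), and dropping series with only positive or only negative powers, gives two forms:

$$
\dot\tau/\tau=\big\langle\mathrm{tr}\,(B_L'B_L^{-1}G_L^{-1}\dot G_L-B_R'B_R^{-1}G_R^{-1}\dot G_R)\big\rangle, \tag{4.3}
$$

$$
\dot\tau/\tau=\big\langle\mathrm{tr}\,(G_R^{-1}G_R'\dot B_RB_R^{-1}-G_L^{-1}G_L'\dot B_LB_L^{-1})\big\rangle+\tfrac12\langle\mathrm{tr}\,\sigma P^{-1}P'\rangle\,\dot s/s . \tag{4.4}
$$

### 4.2 Expansion in minors

Let $\Gamma=G_L(0)^{-1}G_R(\infty)$. We claim that

$$
\tau=\tau_0(s,t),\qquad \tau\,\Gamma_{\eta\eta'}=-\eta'\,\tau_{1/2}(se^{2ja},q^jt),\qquad j=-\tfrac12(\eta+\eta'). \tag{4.5}
$$

The computation is of the type done in [13,17]. We give it in our conventions, on $|q|=1$.

Write $\Pi_R=\Pi+\mathsf a$ and $\Pi_L=\Pi+\mathsf d$, so that $\tau=\det(1+\mathsf{ad})$. The kernels of $\mathsf a$ and $\mathsf d$ are $(b(X)^{-1}b(X')-1)/(X'-X)$, with $b=b_R$ and $b=b_L$ respectively. We label the mode $X^l$ of component $\alpha$ by $h$, and the mode $X^{-l'-1}$ of component $\beta$ by $p$, where

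$$
h=\alpha a-(l+\tfrac12)\varepsilon,\qquad p=\beta a+(l'+\tfrac12)\varepsilon .
$$

Let $E_{ij}$ be the matrix units. Applying (4.1) to both arguments of the kernels, and using $\mathcal A(u)^{-1}\mathcal A(u')=1-(u'-u)E_{21}$, we find

$$
\mathsf a_{hp}=\alpha\,s^{\frac{\beta-\alpha}2}\frac{x_hy_p}{[p-h]},\quad 
\mathsf d_{ph}=\beta\,\frac{x_hy_p}{[p-h]},\quad 
x_h=\frac{\Lambda^{l+\frac12}f_{-\alpha,l}}{[2a]^{1/2}},\quad 
y_p=\frac{\Lambda^{l'+\frac12}f_{\beta,l'}}{[2a]^{1/2}} .
$$

The entries decay exponentially. The Cauchy–Binet expansion of $\tau$, over finite sets of $h$'s and $p$'s of equal size, therefore converges absolutely for small $Q_1,Q_2$.

To compute $\Gamma$, note that $\mathsf u=P^{-1}G_R(\infty)$ satisfies $\Pi_L\mathsf u=\mathsf u$ and $\Pi_R\mathsf u=b_R^{-1}$. Hence $\Gamma=\langle b_L(1+\mathsf{ad})^{-1}b_R^{-1}\rangle$. So $\tau\Gamma_{\eta\eta'}$ is a sum of products of bordered minors, with one more $h$ than $p$. The borders of $\mathsf a$ and $\mathsf d$ are

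$$
\alpha\eta' s^{-\alpha/2}\Lambda^{-1/2}x_h\,e^{\eta'(h+\varepsilon/2)/2},\qquad \Lambda^{-1/2}x_h\,e^{\eta(h+\varepsilon/2)/2}.
$$

These minors are Cauchy determinants with one $p$ sent to $\pm\infty$.

We treat both sums together, with $\nu=0$ for $\tau$ and $\nu=\frac12$ for $\tau\Gamma$. The $p$'s and $h$'s are the particles and holes of two Maya diagrams. These have partitions $Y_\pm$ and charges $\pm n-\nu$, where $2n=\sum\beta-\sum\alpha$. The term labelled by them carries:

- the sign $\prod\alpha\prod\beta=(-1)^{n+\nu}$;
- the powers $s^nt^{|Y|+n^2-\nu^2}$;
- for $\nu=\frac12$, the border factor $\eta' e^{2jna}q^{j(|Y|+n^2-1/4)}$;
- the square of the Cauchy product, times $\prod x_h^2\prod y_p^2$ at $\Lambda=1$.

We encode the last item by a character, assigning $e^u+e^{-u}$ to each factor $[u]^{-2}$. Let $E=\sum e^p-\sum e^h$ and $w_n=2\cosh(a+n\varepsilon)$, and let $*$ invert all exponentials. Summing the geometric series that come from $x_h$ and $y_p$ gives

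$$
\mathrm{ch}=-EE^*+\frac{w_0(E-E^*)}{[\varepsilon]}-2n\sinh 2a\,\coth\frac\varepsilon2 .
$$

Summing over the occupied sites of the Maya diagrams in two ways gives

$$
\frac{w_0}{[\varepsilon]}+E=q^{-\nu}\Big(\frac{w_n}{[\varepsilon]}+[\varepsilon]\mathcal V\Big),\qquad 
\mathcal V=\sum_{\alpha}e^{\alpha(a+n\varepsilon)}\sum_{\square\in Y_\alpha}q^{\mathrm{content}(\square)} .
$$

Multiplying this identity by its conjugate, we obtain

$$
\mathrm{ch}=\Big\{w_n(\mathcal V+\mathcal V^*)+[\varepsilon]^2\mathcal V\mathcal V^*\Big\}+\Big\{\frac{w_n^2-w_0^2}{[\varepsilon]^2}-2n\sinh2a\,\coth\frac\varepsilon2\Big\}.
$$

The first bracket is the tangent character of Nekrasov's function at $a+n\varepsilon$. The second equals $0$ at $n=0$ and $\cosh 2a$ at $n=\pm\frac12$, and its second difference in steps of $\frac12$ is $2\cosh(2a+2n\varepsilon)$. By (2.9) it encodes $1/\ell_n$. This proves (4.5).

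### 4.3 Floquet solutions

We now set $s=e^{\partial_aW}$. By section 3, the series $W$ and its termwise derivatives converge. Moreover $W$ is imaginary, so $|s|=1$. Equations (2.10) and (4.5) give

$$
\tau=e^{\partial_\varepsilon W},\qquad \Gamma=e^{\sigma\,t\partial_tW}. \tag{4.6}
$$

We may therefore take $G_R(\infty)=\gamma_R^\sigma$ and $G_L(0)=\gamma_L^\sigma$, with $\gamma_R/\gamma_L=e^{t\partial_tW}$. Consider

$$
P(q^{1/2}X)\,e^{a\sigma}P(q^{-1/2}X)^{-1}=G_{R,L}(q^{1/2}X)\,\mathcal A_{R,L}\,G_{R,L}(q^{-1/2}X)^{-1}.
$$

By Liouville's theorem this equals $\Lambda(X+X^{-1})E_{11}$ plus a constant matrix. Its determinant is one, so its lower right entry vanishes. A common rescaling of $\gamma_R$ and $\gamma_L$ then brings it to the form

$$
\mathcal A=\mathcal A(\kappa+2\Lambda\cosh x),\qquad \kappa=2\cosh a+O(e^{-a}).
$$

The function $y=e^aP_{++}(q^{1/2}X)/P_{++}(q^{-1/2}X)$ solves (2.4) and has $\langle\log y\rangle=a$. Thus $\kappa(a)$ is the inverse of the quantum mirror map.

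### 4.4 Entire solutions

We write $f^\pm(x)=f(x\pm\varepsilon/2)$ and $\Delta f=f^+-f^-$. Appendix A constructs an entire matrix $\Phi$ with $\Phi^+=\mathcal A(2\cosh a+e^x)\Phi^-$. Where the series converge, it equals

$$
\Phi(x)=B(e^x)\,e^{-iax\sigma/\hbar}\,m^{\sigma/2}\,\tilde B(e^{\tilde x})^{\mathsf T},\qquad m=-ie^{i\theta}, \tag{4.7}
$$

$$
\theta(a)=\frac{2a^2}\hbar-\frac{\pi^2}{3\hbar}-\frac\hbar{12}+\sum_{\zeta>0}\mathrm{Res}\,\frac{\pi\cot(\pi\zeta)\cot(\hbar\zeta/2)\,e^{-2a\zeta}}{\zeta}. \tag{4.8}
$$

Put $\Phi_R(x)=\Phi(x+\lambda)$ and $\Phi_L(x)=\sigma_1\Phi(\lambda-x)\sigma_1$. We solve the dual of (4.2), in the variable $e^{\tilde x}$, at

$$
\tilde s=-s^{-1}e^{2i\theta-4ia\lambda/\hbar}. \tag{4.9}
$$

With compatible roots, $\Phi_{R,L}=B_{R,L}\,e^{-iax\sigma/\hbar}(s\tilde s)^{\pm\sigma/4}\tilde B_{R,L}^{\mathsf T}$. Therefore

$$
\Psi:=P\,e^{-iax\sigma/\hbar}(s\tilde s)^{-\sigma/4}\tilde P^{\mathsf T}=G_R\Phi_R\tilde G_R^{\mathsf T}=G_L\Phi_L\tilde G_L^{\mathsf T}. \tag{4.10}
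$$

The last two expressions are analytic in overlapping half-planes, so $\Psi$ is entire. Its determinant is one. Since $e^{\tilde x}$ has period $\varepsilon$, it satisfies $\Psi^+=\mathcal A\Psi^-$.

Let $(\psi_1,\psi_2)$ be the first row of $\Psi^-$, which is also the second row of $\Psi^+$. Both entries solve

$$
\psi(x+i\hbar)+\psi(x-i\hbar)=(\kappa+2\Lambda\cosh x)\,\psi(x). \tag{4.11}
$$

The off-diagonal entries of $G_{R,L}$ are $O(e^{-|x|})$ at the respective ends. The bound (A.3) then gives

$$
|\psi_{1,2}(x+iy)|\le Ce^{(|y|/\hbar-1/2)|x|},\qquad |y|\le\hbar. \tag{4.12}
$$

## 5 The spectral determinant

### 5.1 The resolvent

The kernel of $(\mathsf O+\kappa)^{-1}$ is

$$
\mathsf R(x,x')=\frac i{2\hbar}\,\frac{\psi_1(x)\psi_2(x')-\psi_2(x)\psi_1(x')}{\sinh(\pi(x-x')/\hbar)} .
$$

To see this, take $g\in C_c^\infty(\mathbb R)$. The function $\mathsf Rg$ is analytic for $|\mathrm{Im}\,x|<\hbar$. It obeys (4.12) with an extra factor $e^{-\pi|x|/\hbar}$, so it lies in the form domain of $\mathsf O$.

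Now apply $\mathsf O+\kappa$, using the boundary values at $x\pm i\hbar$. The principal values cancel by (4.11), because the denominator changes sign. Each of the two poles contributes $g/2$, because $\det\Psi=1$. Hence $(\mathsf O+\kappa)\mathsf Rg=g$ when tested against entire functions with Gaussian decay in horizontal strips. These functions are a form core, as one sees by applying $e^{-\epsilon\mathsf x^2}e^{-\epsilon\mathsf p^2}$ and letting $\epsilon\to0$. This identifies the resolvent.

By Mercer's theorem, and since $\mathcal A^{-1}\dot{\mathcal A}=-\dot\kappa E_{21}$,

$$
\frac{\dot\Xi}{\Xi}=\frac i{2\pi}\int_{\mathbb R}\omega[\Psi]\,dx,\qquad 
\omega[\Psi]:=\mathrm{tr}\big((\Psi'\Psi^{-1})^-\mathcal A^{-1}\dot{\mathcal A}\big)=\dot\kappa\,(\psi_1'\psi_2-\psi_1\psi_2'). \tag{5.1}
$$

We define $\omega$ in the same way for solutions of the equations with matrices $\mathcal A_{R,L}$.

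### 5.2 Reduction to constant terms

On the right half-line put $\mathsf Y=\tilde G_R^{\mathsf T}$, $\hat\Phi=\Phi_R\mathsf Y$, $L=\hat\Phi'\hat\Phi^{-1}$ and $\xi=G_R^{-1}\dot G_R$. We have

$$
\mathcal A=G_R^+\mathcal A_R(G_R^-)^{-1},\qquad L^+=\mathcal A_R'\mathcal A_R^{-1}+\mathcal A_RL^-\mathcal A_R^{-1},
$$

$$
\Delta(\Phi_R^{-1}\dot\Phi_R)=(\Phi_R^-)^{-1}\mathcal A_R^{-1}\dot{\mathcal A}_R\,\Phi_R^- .
$$

Substituting these relations in (5.1) gives

$$
\omega[\Psi]=\omega[\Phi_R]+\Delta h_R+r_R, \tag{5.2}
$$

$$
h_R=\mathrm{tr}(L\xi)+\mathrm{tr}(\mathsf Y'\mathsf Y^{-1}\Phi_R^{-1}\dot\Phi_R),\qquad 
r_R=-\dot\kappa\,(G_R'G_R^{-1})^-_{12}-\Lambda e^x\,\xi^+_{21}.
$$

Because $G_R(\infty)$ is diagonal, $r_R$ is a power series in $e^{-x}$. The same decomposition holds on the left, where $r_L$ is a power series in $e^x$.

Near $\mathrm{Re}\,x=0$, all these functions are sums of terms $e^{cx}$ and $xe^{cx}$ with $c\in\mathbb Z+\frac{2\pi}\hbar\mathbb Z+\{0,\pm2ia/\hbar\}$. The coefficients decay exponentially. We let $\langle f\rangle$ be the coefficient of $1$, and $\mathcal Pf$ the termwise primitive without constant term. The latter converges because $2\pi/\hbar$ is a quadratic irrational.

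Define $I_{x_0}[f]=\int_0^{x_0}f\,dx+\mathcal Pf(0)$, so that $\int_{-x_0}^{x_0}=I_{x_0}-I_{-x_0}$. Term by term, $\Delta\mathcal Ph-\mathcal P\Delta h=\varepsilon\langle h\rangle$. Therefore

$$
I_{x_0}[\Delta h]=\int_{x_0-\varepsilon/2}^{x_0+\varepsilon/2}h\,dx-\varepsilon\langle h\rangle . \tag{5.3}
$$

As $x_0\to\infty$, with upper signs for $R$, we have $I_{\pm x_0}[r_{R,L}]=\pm\langle r_{R,L}\rangle x_0+o(1)$. Appendix A shows that

$$
\int_{\pm x_0-\varepsilon/2}^{\pm x_0+\varepsilon/2}h_{R,L}\,dx=2\,\frac{\dot\gamma_{R,L}}{\gamma_{R,L}}\,(x_0+\lambda)+o(1), \tag{5.4}
$$

$$
\pm I_{\pm x_0}\big[\omega[\Phi_{R,L}]\big]=-iD\theta+\frac{2ia\lambda}\hbar+o(1). \tag{5.5}
$$

The terms linear in $x_0$ must cancel, since the integral (5.1) converges. Using $\gamma_R/\gamma_L=e^{t\partial_tW}$, we are left with

$$
\int_{\mathbb R}\omega[\Psi]\,dx=-2iD\theta+\frac{4ia\lambda}\hbar+\lambda\,\partial_\lambda\partial_aW-\varepsilon\,\langle h_R-h_L\rangle . \tag{5.6}
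$$

### 5.3 Evaluation of the constant terms

Insert the factorized form of $\Phi_{R,L}$ into $h_{R,L}$. Off-diagonal entries conjugated by $e^{-iax\sigma/\hbar}$ have no constant term. Since $\hbar/2\pi$ is irrational, the constant term of a series in $e^x$ times a series in $e^{\tilde x}$ is the product of their constant terms. With $\mathfrak n=\frac12\langle\mathrm{tr}\,\sigma\tilde P^{-1}\tilde P'\rangle$, we find on either side

$$
\begin{aligned}
\langle h\rangle={}&\langle\mathrm{tr}\,B'B^{-1}\xi\rangle+\Big(\mathfrak n-\frac{ia}\hbar\Big)\langle\mathrm{tr}\,\sigma B^{-1}\xi B\rangle\\
&+\langle\mathrm{tr}\,\tilde G^{-1}\tilde G'\,\dot{\tilde B}\tilde B^{-1}\rangle+\mathfrak n\Big(\mathrm{tr}\,\sigma B_0^{-1}\dot B_0\pm\frac12\,\partial_a\log(s\tilde s)\Big),
\end{aligned}
$$

where $B_0=B_R(0)=B_L(\infty)$. In the difference $R-L$, the four terms give:

1. $-\dot\tau/\tau$, by (4.3);
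2. $-(\mathfrak n-ia/\hbar)\,\dot s/s$, by computing $\langle\mathrm{tr}\,\sigma P^{-1}\dot P\rangle$ from both sides of (4.2);
3. $\frac{2\pi}\hbar\,\partial_a\log\tilde\tau-\mathfrak n\,\partial_a\log\tilde s$, by the dual of (4.4);
4. $\mathfrak n\,\partial_a\log(s\tilde s)$.

The quantity $\mathfrak n$ cancels. By (4.6),

$$
\langle h_R-h_L\rangle=\frac{2\pi}\hbar\,\partial_a\log\tilde\tau-\partial_\varepsilon\partial_aW+\frac{ia}\hbar\,\partial_a^2W .
$$

In (5.6) the three derivatives of $W$ now combine into $D\partial_aW=\partial_a(D-1)W$. Therefore

$$
\partial_a\log\Xi=\frac{D\theta}\pi+\partial_a\Big(-\frac{\lambda a^2}{\pi\hbar}+\frac i{2\pi}(D-1)W+\log\tilde\tau\Big). \tag{5.7}
$$

### 5.4 The sum over shifts

Define

$$
\mathcal J(a)=\frac{2a^3}{3\pi\hbar}+\Big(\frac\pi{3\hbar}-\frac\hbar{12\pi}\Big)a+U(2a),\qquad 
J_0=\mathcal J-\frac{\lambda a^2}{\pi\hbar}+\frac i{2\pi}(D-1)W .
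$$

In (4.8), $D$ acts on $\cot(\hbar\zeta/2)e^{-2a\zeta}$ as $\zeta\partial_\zeta$. An integration by parts, compared with (3.4), gives $D\theta=\pi\,\partial_a\mathcal J$. So (5.7) integrates to

$$
\Xi=\text{const}\cdot e^{J_0}\,\tilde\tau . \tag{5.8}
$$

On the other hand, (2.6) says that $J=J_0+\log\tilde{\mathcal Z}(\tilde a,\tilde t)$, up to a constant independent of $a$. The shift $\mu\to\mu+2\pi in$ sends $a\to a+2\pi in$ and $\tilde a\to\tilde a+n\tilde\varepsilon$. Comparing the series in (3.4) and (4.8) term by term gives

$$
e^{\mathcal J(a\pm i\pi)-\mathcal J(a)}=\frac{e^{\pm i\theta(a)}}{[2\tilde a]} .
$$

The product of these two equations reproduces the dual of the recursion (2.9). Hence $e^{\mathcal J(a+2\pi in)-\mathcal J(a)}=e^{2in\theta}/\tilde\ell_n$.

The quadratic term of $J_0$ contributes the factor $e^{-4ina\lambda/\hbar}\,\tilde t^{\,n^2}$, and the term with $W$ contributes $s^{-n}$. By (4.9),

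$$
e^{J(\mu+2\pi in)}=\text{const}\cdot e^{J_0(a)}\,\frac{(-\tilde s)^n\,\tilde t^{\,n^2}}{\tilde\ell_n}\,\tilde{\mathcal Z}(\tilde a+n\tilde\varepsilon,\tilde t),
$$

with a constant independent of $n$ and $a$. By (2.8) and (4.5), the sum over $n$ is a constant times $e^{J_0}\tilde\tau$. Together with (5.8) and the reduction at the end of section 3, this proves (2.7).

## 6 Exact results for ABJ(M) theories

The values (2.2) lie inside the strip where (2.7) holds. The polynomial part of $J$ becomes $C_k\mu^3/3+B_{k,M}\,\mu$, with

$$
C_k=\frac2{\pi^2k},\qquad B_{k,M}=\frac1{3k}-\frac k{12}+\frac k2\Big(\frac Mk-\frac12\Big)^2 .
$$

For $M=0$ we have $\tilde Q_{1,2}=-e^{-4\mu_{\rm eff}/k}$ and $Q_{1,2}=q^{\pm1/2}e^{-2\mu_{\rm eff}}$, and $D=\mu_{\rm eff}\partial_{\mu_{\rm eff}}+k\partial_k$. Then (2.6) is the grand potential of [6]. This proves in particular that bound states are absorbed in $\mu_{\rm eff}$, and that the membrane coefficients obey $\tilde c_\ell=-k^2\partial_k(\tilde b_\ell/2\ell k)$, as conjectured in [5].

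**Theta functions at every integer level.** For integer $k$, the poles in (3.4) have order at most three. So $J$ is a cubic polynomial in $\mu_{\rm eff}$ with leading coefficient $C_k/3$, and its other coefficients are invariant under $\mu\to\mu+2\pi ik$. Let $J_1$ and $J_2$ be its first two derivatives with the coefficients held fixed. We split the sum in (2.7) into classes modulo $k$ and use $n^3\equiv n \pmod 3$, as in [8,9]. This gives

$$
\Xi(\mu)=e^{A}\sum_{r=0}^{k-1}\Big\{e^{J}\,\vartheta_3\Big(kJ_1-\frac{8k^2}3,\ 2\pi ik^2J_2\Big)\Big\}_{\mu\to\mu+2\pi ir}, \tag{6.1}
$$

where $\vartheta_3(v,\tau)=\sum_ne^{i\pi n^2\tau+2\pi inv}$.

**The $\mathcal N=8$ theories.** For $k=2$ and $M=0,1$, the closed formulae of [8] are evaluations of (2.7), so they no longer rest on a conjecture. Their continuation to $e^\mu=0$, carried out there, fixes $A$. For $k=1$, the evaluation in [8] also uses an identity between BPS series that was left unproved, and we do not prove it. That identity affects only a nonvanishing prefactor, and not the theta function.

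**Large $N$ and complex $N$.** Unfolding the sum (2.7) in Cauchy's formula gives

$$
Z(N,k;M)=e^A\int_{\mu_1-i\infty}^{\mu_1+i\infty}\frac{d\mu}{2\pi i}\,e^{J(\mu)-N\mu},\qquad \mu_1>\mu_0 . \tag{6.2}
$$

The integrand has Gaussian decay, so (6.2) is an entire function of $N$ for every $k$ and $M$. Beyond the $\mathcal N=8$ cases, [8] had only numerical indications of this property.

Finally, take $\mu_1=\sqrt{(N-B_{k,M})/C_k}$ and use (3.5). As $N\to\infty$,

$$
Z(N,k;M)=e^A\,C_k^{-1/3}\,\mathrm{Ai}\big(C_k^{-1/3}(N-B_{k,M})\big)\,\big(1+O(e^{-c\sqrt N})\big),
$$

and (6.2) contains all the corrections.

## 7 Conclusions

We have derived the full dependence of the ABJ(M) grand partition function on the chemical potential from the matrix model. The two kinds of instantons come from two Widom constants related by modular duality. In one of them, the blowup equations collapse the sum over charges to the NS free energy. In the other, that sum survives as the sum over shifts of $\mu$.

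Two questions remain. The first is the closed form of $A(\hbar,\lambda)$, which should follow from varying $\lambda$ and $\hbar$ in section 5. The second is the extension to other mirror curves. The gluing argument is natural for curves that engineer gauge theories, but the bound of section 3 used the exchange of base and fibre, and would need a substitute.

## A The one-wall problem

### A.1 The solution

Let $S$ be the double sine function, normalized by

$$
S(z+\tfrac{i\hbar}2)=2\cosh\tfrac z2\;S(z-\tfrac{i\hbar}2),\qquad S(z+i\pi)=2\cosh\tfrac{\tilde z}2\;S(z-i\pi),\qquad S(z)S(-z)=1 .
$$

Its zeros lie at $i\delta+i\hbar\mathbb Z_{\ge0}+2\pi i\mathbb Z_{\ge0}$. For $\mathrm{Re}\,z>0$ it has the standard expansion

$$
\log S=-i\Big(\frac{z^2}{4\hbar}+\frac\hbar{48}+\frac{\pi^2}{12\hbar}\Big)-\frac i2\sum_{w\ge1}\frac{(-1)^w}w\Big(\frac{e^{-wz}}{\sin\frac{w\hbar}2}+\frac{e^{-w\tilde z}}{\sin\frac{w\tilde\hbar}2}\Big). \tag{A.1}
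$$

For general $\hbar$ the sum is read as a contour integral. Following [21], define

$$
\varphi(x)=\mathcal N\int\frac{e^{-ipx/\hbar}\,dp}{S(p-a+i\delta)\,S(p+a+i\delta)},\qquad\mathcal N>0 .
$$

The contour passes below $\pm a$ and goes to infinity along $\arg p=\pi/4$ and $3\pi/4$. The function $\varphi$ is entire and is real on the real axis. The functional equations of $S$ give

$$
\varphi(x+i\hbar)+\varphi(x-i\hbar)=(2\cosh a-e^x)\varphi,\qquad 
\varphi(x+2\pi i)+\varphi(x-2\pi i)=(2\cosh\tilde a-e^{\tilde x})\varphi . \tag{A.2}
$$

By the first equation, in a left half-plane we can write $\varphi=\sum_\alpha e^{-i\alpha ax/\hbar}f_\alpha(-e^x)\,g_\alpha(e^{\tilde x})$, where the $g_\alpha$ are Laurent series. The second equation gives

$$
[l\tilde\varepsilon]\,[2\alpha\tilde a+l\tilde\varepsilon]\,g_{\alpha,l}=-g_{\alpha,l-1}.
$$

All negative modes therefore vanish, and $g_\alpha=m_\alpha\tilde f_\alpha(-e^{\tilde x})$. The constants $m_\pm$ come from the residues at $p=\pm a$. By (A.1),

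$$
\frac{m_+}{m_-}=\frac1{S(2a+i\delta)\,S(2a-i\delta)}=-ie^{i\theta}.
$$

We choose $\mathcal N$ so that $m_+m_-[2a][2\tilde a]=1$. Then $\Phi_{\eta\eta'}(x)=\varphi(x+i\eta\hbar/2+i\eta'\pi)$ satisfies (4.7).

### A.2 Growth and boundary terms

Let $p=u+iv$. By (A.1), the integrand of $\varphi(x+iy)$ is bounded by $C\exp\{(v(x-|u|)+(|y|-\delta)|u|)/\hbar\}$. Choosing the contour $v=\max(-2\delta,|u|-x)$ gives

$$
|\varphi(x+iy)|\le Ce^{(|y|-\delta)x/\hbar},\qquad x\to+\infty, \tag{A.3}
$$

uniformly for bounded $y$. Derivatives in $x$, $a$ or $\hbar$ cost only powers of $x$, which the symbol $\lesssim$ will ignore.

We now prove (5.4) on the right; the left follows by reflection. The function $h_R$ is unchanged when $\mathsf Y$ is multiplied by a constant on the right, so we may take $\mathsf Y=1+O(e^{-\tilde x})$. At $x+iy$ with $|y|\le\hbar/2$, (A.3) gives

$$
\hat\Phi_{\pm\pm}\lesssim e^{\pm yx/\hbar},\qquad \hat\Phi_{\pm\mp}\lesssim e^{(\pm y-2\pi)x/\hbar}+e^{-(\hbar\pm y)x/\hbar}. \tag{A.4}
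$$

The same bounds hold for $\Phi_R$. They have three consequences:

- $\Phi_R^{-1}\dot\Phi_R\lesssim1$, so the second term of $h_R$ tends to zero.
- $\hat\Phi_{+-}\hat\Phi_{-+}$ is exponentially small, so $\hat\Phi_{++}\hat\Phi_{--}\to1$.
- The off-diagonal entries of $L$, multiplied by $e^{-x}$, tend to zero.

Since $\xi=(\dot\gamma_R/\gamma_R)\sigma+O(e^{-x})$, we obtain

$$
h_R=2\,\frac{\dot\gamma_R}{\gamma_R}\,(\log\hat\Phi_{++})'+o(1).
$$

The difference equation and (A.4) give $\hat\Phi^+_{++}/\hat\Phi^-_{++}=e^{x+\lambda}(1+o(1))$. Reality of $\varphi$ gives $\hat\Phi_{++}(x+iy)\,\overline{\hat\Phi_{++}(x-iy)}\to1$. Hence the argument of $\hat\Phi_{++}$ is asymptotically even in $y$, and no multiple of $2\pi i$ appears when we integrate. This proves (5.4).

### A.3 The one-wall trace

Let $\varphi_\pm(x)=\varphi(x\pm i\pi)$, so that $\omega:=\omega[\Phi]=[2a](\varphi_+'\varphi_--\varphi_+\varphi_-')$. Define

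$$
\mathcal D=x\partial_x+a\partial_a+\hbar\partial_\hbar,\qquad \mathcal K=[2a]\,(\varphi_-\mathcal D\varphi_+-\varphi_+\mathcal D\varphi_-).
$$

The operator $\mathcal D$ annihilates $\tilde a$ and $\tilde x$. Applying it to the second equation in (A.2) gives

$$
\mathcal K(x+i\pi)-\mathcal K(x-i\pi)=i\pi\big(\omega(x+i\pi)+\omega(x-i\pi)\big). \tag{A.5}
$$

By (A.3), $\mathcal K$ and $\omega$ are $\lesssim e^{-x}$ at $+\infty$ in the strip $|\mathrm{Im}\,x|\le\pi$. At $-\infty$, the residues at $p=\pm a$ give

$$
\omega\to-\frac{2ia}\hbar,\qquad \mathcal K=iD\theta-\frac{2iax}\hbar+o(1).
$$

Integrating (A.5) from $x_1$ to $+\infty$, we find

$$
\int_{x_1}^\infty\omega\,dx=-iD\theta+\frac{2iax_1}\hbar+o(1),\qquad x_1\to-\infty .
$$

For $f=\omega[\Phi_R]=\omega(x+\lambda)$, the quantity $\int_{x_1}^\infty f\,dx+\mathcal Pf(x_1)$ is independent of $x_1\le0$. Letting $x_1\to-\infty$ gives (5.5) on the right. The left follows from $\omega[\Phi_L](x)=\omega(\lambda-x)$.
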